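\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Plug-in Estimation Is Nearly Minimax for Every Concave Functional, with Rates for Marginal Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how accurately the value of a marginal problem, or its Wasserstein distributionally robust version, can be estimated when nothing is assumed about the marginals. Our main theorem applies to every bounded concave functional of one or several distributions. At rates slower than the parametric one, it shows that no estimator with $n$ observations has a better worst-case rate than the plug-in estimator with $n\log n$ observations. The factor $\log n$ is sharp, and concavity cannot be weakened to quasi-concavity. In particular, the plug-in estimator has the minimax exponent for every bounded objective, number of marginals, transport cost and radius. For marginal problems with two marginals we identify this exponent for every bounded measurable objective. It equals $1/\max\{2,p\}$, where $p$ is the growth exponent of a scale-sensitive tropical rank. Applications cover bounds on the dispersion of treatment effects, scalar and multivariate Makarov bounds, risk aggregation, and robust decisions under data combination.
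\end{abstract}

\section{Introduction}

A \emph{marginal problem} maximizes the expectation of a function $g$ over all joint distributions with prescribed marginals. Its value is the sharp bound on a distributional treatment effect, on an aggregate risk with unknown dependence, or on a parameter that involves several unlinked data sets. Building on Blanchet and Murthy (2019), Fan, Park and Xu (2023) let each marginal vary in a Wasserstein ball. They develop the population theory of the resulting \emph{Wasserstein distributional model risk} (W-DMR), and they leave estimation and inference open.

In practice the marginals are replaced by empirical measures. This \emph{plug-in estimator} understates the worst case, and its bias can decay very slowly. The basic statistical question is whether some other estimator can do substantially better.

Answers are known for particular objectives. For Wasserstein distances in high dimension $d$, the plug-in rate is $n^{-1/d}$, and Niles-Weed and Rigollet (2022) prove a minimax lower bound of order $(n\log n)^{-1/d}$; see also Liang (2019). Manole and Niles-Weed (2024) treat smooth convex translation-invariant costs, and Kato and Wang (2026) treat marginals with vanishing separation. For entropy and total variation on large alphabets, the best estimator with $n$ observations behaves like the plug-in estimator with $n\log n$ observations; see Valiant and Valiant (2011), Jiao et al.\ (2015), Wu and Yang (2016), and Jiao, Han and Weissman (2018). Hao and Orlitsky (2020) obtain such a gain for a broad class of additive functionals. General lower bounds exist for symmetric properties (Valiant, 2011) and for some distribution-free testing problems (Blais, Ferreira Pinto and Harms, 2021). These arguments use the geometry, symmetry or additive form of the target. A general marginal problem has none of these features.

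On the theoretical side, we prove three results. First, concavity alone limits the possible gain to a factor $\log n$ in the sample size. If any estimator of a bounded concave functional has worst-case risk $O(n^{-a})$ with $a<1/2$, then the plug-in estimator has worst-case risk $O((n/\log n)^{-a})$. The underlying inequality is nonasymptotic, and its constant depends on neither the functional nor the sample spaces. It covers the W-DMR with any number of marginals, as well as the optimal value of a stochastic program with bounded loss. To our knowledge, no comparison of this generality was available. Second, for two marginals, a single combinatorial parameter of $g$ decides whether uniformly consistent estimation is possible and determines the minimax exponent. Third, a positive radius never lowers that exponent, and it can make an inestimable bound estimable.

On the applied side, we compute the parameter in several examples. The bound on the mean squared Euclidean norm of a $d$-dimensional treatment effect has the known exponent $2/d$ for $d\ge5$. With the $\ell_1$ norm the exponent becomes $2/(2d-1)$ for $d\ge3$. Makarov bounds for vector outcomes admit no uniformly consistent estimator, while their robust versions are estimable at a polynomial rate.

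Our lower bound compares two priors with matching moments, as in Lepski, Nemirovski and Spokoiny (1999), Raskhodnikova et al.\ (2009), and Wu and Yang (2016). Niles-Weed and Rigollet (2022) transfer such priors to a metric space by placing atoms at random. The new step is to draw the atoms from a distribution at which the plug-in estimator is biased. Concavity then bounds the mean of the functional under both priors in terms of that same bias at other sample sizes. The resulting recursion can be solved without ever evaluating the functional. The conclusion is a statistical counterpart of the inverse theorems of approximation theory, such as that of Berens and Lorentz (1972).

Section~\ref{sec:setup} gives the framework and the examples. Section~\ref{sec:main} states the comparison theorem, and Section~\ref{sec:rank} characterizes the rate. Section~\ref{sec:examples} returns to the examples, and Section~\ref{sec:conclusion} concludes. Proofs are in the appendices.

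We use the following notation. The set of Borel probability measures on a Polish space $\cS$ is $\cP(\cS)$. We write $P\varphi=\int\varphi\,dP$ and $[k]=\{1,\dots,k\}$. The relation $u_n\lesssim v_n$ means that $u_n\le Cv_n$ for all $n\ge2$, with $C$ independent of $n$, and $\asymp$ denotes inequalities in both directions. The same symbols are used for functions of $\eps\in(0,1]$. An unadorned $C$ in a displayed bound is an absolute constant that may change between occurrences. Logarithms are natural.

\section{Estimation of the W-DMR and Motivating Examples}\label{sec:setup}

\subsection{A Review of W-DMR in Marginal Problems}

Let $\cS_1,\dots,\cS_L$ be Polish spaces, and let $\mu=(\mu_1,\dots,\mu_L)$ range over $\mathcal M=\prod_\ell\cP(\cS_\ell)$. For a bounded Borel function $g$ on $\prod_\ell\cS_\ell$, the value of the marginal problem is
\[
T_g(\mu)=\sup_{\gamma\in\Pi(\mu)}\int g\,d\gamma ,
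\]
where $\Pi(\mu)$ is the set of couplings. Let $c_\ell:\cS_\ell^2\to[0,\infty]$ be Borel costs that vanish exactly on the diagonal, and let $\boldsymbol K_\ell$ be the associated optimal transport costs. Writing $\gamma_\ell$ for the $\ell$th marginal of $\gamma$, the W-DMR at radius $\delta\in[0,\infty)^L$ is
\[
\cI_\delta(\mu)=\sup\Big\{\int g\,d\gamma:\ \boldsymbol K_\ell(\mu_\ell,\gamma_\ell)\le\delta_\ell\ \text{ for all }\ell\Big\}.
\]
For $L=2$ and $\delta\in(0,\infty)^2$, Theorem 3.1 of Fan, Park and Xu (2023) gives
\begin{equation}\label{eq:dual}
\cI_\delta(\mu)=\inf_{\lambda\in[0,\infty)^2}\big\{\langle\lambda,\delta\rangle+T_{g_\lambda}(\mu)\big\},
\end{equation}
where
\[
g_\lambda(x,y)=\sup_{x',y'}\big\{g(x',y')-\lambda_1c_1(x,x')-\lambda_2c_2(y,y')\big\}.
\]
We use \eqref{eq:dual} only for finite continuous costs.

\subsection{Minimax Risk and Plug-in Risk}

We observe $L$ independent samples. The $\ell$th consists of $n$ independent draws from $\mu_\ell$. Let $\widehat\mu_n$ be the tuple of empirical measures. An estimator is a universally measurable function of the data. For $T:\mathcal M\to\mathbb R$, define
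\[
R(n)=\inf_{\widehat T}\sup_{\mu\in\mathcal M}\E_\mu|\widehat T-T(\mu)|,
\qquad
\Delta(n)=\sup_{\mu\in\mathcal M}\E_\mu|T(\widehat\mu_n)-T(\mu)|.
\]
The minimax risk $R$ is nonincreasing, and $R\le\Delta$. The \emph{exponent} of a bounded nonnegative sequence $u$ is
\[
e(u)=\sup\{a\in[0,1/2]:u(n)\lesssim n^{-a}\}.
\]

\begin{assumption}\label{ass:T}
The functional $T$ is bounded, it is concave in each argument when the others are fixed, and $T(\widehat\mu_n)$ is universally measurable for every $n$.
\end{assumption}

Concavity refers to mixtures of measures. No continuity is required. Convex functionals are covered by changing the sign.

\begin{remark}\label{rem:concave}
Both $T_g$ and $\cI_\delta$ satisfy Assumption~\ref{ass:T}. Each $\boldsymbol K_\ell$ is jointly convex, so a mixture of measures feasible for $\mu$ and for $\mu'$ is feasible for the same mixture of $\mu$ and $\mu'$. This gives concavity. Both values are upper semianalytic, hence universally measurable, by Proposition 7.47 of Bertsekas and Shreve (1978).
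\end{remark}

\subsection{Motivating Examples}

\subsubsection{Dispersion of Treatment Effects}
A randomized experiment identifies the distributions of two potential outcomes $Y_1,Y_2\in[0,1]^d$, but not their joint distribution. The sharp lower bound on $\E\|Y_2-Y_1\|^2$ is a marginal problem. We ask how the choice of norm affects its estimation.

\subsubsection{Makarov Bounds}
The objective $g(x,y)=\mathbf 1\{x+y\le z\}$ gives the upper Makarov bound on the distribution function of a sum. For vectors, with the inequality read coordinatewise, it bounds a joint distribution function. After a change of sign, this includes the probability that a treatment improves several outcomes at once.

\subsubsection{Risk Aggregation and Robust Decisions}
A regulator may want the worst Expected Shortfall of $L$ risks over a W-DMR uncertainty set. A decision maker who combines two data sets may want the smallest worst-case loss over a set of actions. Such values rarely have a closed form.

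\section{Near-Optimality of the Plug-in Estimator}\label{sec:main}

\subsection{The Comparison Theorem}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:T} hold, and let $0<a<1/2$.
\begin{enumerate}
\item[(i)] For all integers $n\ge2$ and $N\ge n\log n$,
\begin{equation}\label{eq:main}
\Delta(N)\le\frac{CL}{(1-2a)^3}\,\max_{1\le m\le n}\Big(\frac mn\Big)^aR(m).
\end{equation}
\item[(ii)] If $\Delta(n)\asymp n^{-a}$, then $(n\log n)^{-a}\lesssim R(n)\lesssim n^{-a}$.
\end{enumerate}
\end{theorem}

The maximum in \eqref{eq:main} is of order $R(n)$ whenever $m^aR(m)$ is nondecreasing up to a constant factor. This holds for a suitable $a$ if, for instance, $R(m)\asymp m^{-a'}(\log m)^b$ with $a'<1/2$. In such cases \eqref{eq:main} reads
\[
\Delta(\lceil n\log n\rceil)\lesssim R(n)\le\Delta(n).
\]
Part (ii) turns a two-sided analysis of the plug-in estimator into a lower bound for all estimators.

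\begin{corollary}\label{cor:main}
Under Assumption~\ref{ass:T}, the following hold.
\begin{enumerate}
\item[(i)] A uniformly consistent estimator exists if and only if the plug-in estimator is uniformly consistent.
\item[(ii)] If $R(n)\lesssim n^{-a}$ with $0<a<1/2$, then $\Delta(n)\lesssim(n/\log n)^{-a}$. If $R(n)\lesssim n^{-1/2}$, then $\Delta(n)\lesssim n^{-1/2}(\log n)^{7/2}$.
\item[(iii)] $e(R)=e(\Delta)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The same limit applies to inference. Suppose that confidence intervals have coverage at least $0.95$ and expected length at most $An^{-a}$, uniformly in $\mu$, with $a\le1/2$. By Markov's inequality, the midpoint is within $10An^{-a}$ of $T(\mu)$ with probability at least $0.85$. Take the median of the midpoints from $\lceil4\log n\rceil$ disjoint subsamples of equal size, and truncate it to $[\inf T,\sup T]$. Hoeffding's inequality gives $R(n)\lesssim(n/\log n)^{-a}$. Hence $a\le e(\Delta)$.
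\end{remark}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item[(i)] For each $a\in(0,1/2)$, there is $g:\mathbb N^2\to[0,1]$ such that $T_g$ has $\Delta(n)\gtrsim n^{-a}$ and $R(n)\lesssim(n\log n)^{-a}$.
\item[(ii)] The bounded quasi-concave functional $T(P)=-\big(\sum_xP(x)^2\big)^{1/4}$ on $\cP(\mathbb N)$ has $\Delta(n)\ge n^{-1/4}$ and $R(n)\lesssim n^{-1/2}$.
\end{enumerate}
\end{proposition}

Part (i) shows that $n\log n$ cannot be replaced by a sequence of smaller order in Theorem~\ref{thm:main}, even for marginal problems. Part (ii) shows that without concavity, $n$ observations can be worth $n^2$ plug-in observations.

\section{Characterization of the Minimax Rate}\label{sec:rank}

In this section $L=2$, and $g$ is Borel with values in $[0,1]$.

\subsection{Marginal Problems}

\begin{definition}
Pairs $(x_1,y_1),\dots,(x_k,y_k)$ are \emph{$\eps$-separated for $g$} if there are real numbers $\alpha_i,\beta_i$ such that
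\[
g(x_i,y_i)=\alpha_i+\beta_i\quad\text{for all }i,
\qquad
g(x_i,y_j)\le\alpha_i+\beta_j-\eps\quad\text{for all }i\ne j.
\]
The \emph{rank} $\rk_g(\eps)$ is the supremum of such $k$. The \emph{dimension} of $g$ is
\[
\dim g=\limsup_{\eps\downarrow0}\frac{\log\rk_g(\eps)}{\log(1/\eps)}\in[0,\infty].
\]
\end{definition}

Thus matching $x_i$ with $y_i$ is optimal, and every other matching loses at least $\eps$ per reassigned point. In particular, for $i\ne j$,
\begin{equation}\label{eq:pair}
g(x_i,y_i)+g(x_j,y_j)-g(x_i,y_j)-g(x_j,y_i)\ge2\eps.
\end{equation}
For a finite matrix, $\rk_g(\eps)$ tends to the tropical rank of Develin, Santos and Sturmfels (2005) as $\eps\downarrow0$. Its role here parallels that of scale-sensitive dimensions in learning theory (Alon et al., 1997).

\begin{theorem}\label{thm:rank}
Let $T=T_g$.
\begin{enumerate}
\item[(i)] A uniformly consistent estimator exists if and only if $\rk_g(\eps)<\infty$ for every $\eps>0$.
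\item[(ii)] $e(R)=e(\Delta)=1/\max\{2,\dim g\}$.
\item[(iii)] If $\rk_g(\eps)\asymp\eps^{-p}$ with $p>2$, then
\[
\Delta(n)\asymp n^{-1/p}\qquad\text{and}\qquad(n\log n)^{-1/p}\lesssim R(n)\lesssim n^{-1/p}.
\]
If $\dim g<2$, then $\Delta(n)\lesssim n^{-1/2}$.
\end{enumerate}
\end{theorem}

The rank does not change when the two arguments of $g$ are exchanged, so it can be bounded using either sample space. This agrees with the lower complexity adaptation principle of Hundrieser, Staudt and Munk (2024), who bound the plug-in risk through covering numbers of dual potentials.

\subsection{Positive Radius}

\begin{theorem}\label{thm:robust}
Let $T=\cI_\delta$, where $\delta\in(0,\infty)^2$ and the costs $c_1,c_2$ are finite and continuous. Let $p>2$.
\begin{enumerate}
\item[(i)] If $\rk_g(\eps)\le A\eps^{-p}$ for $0<\eps\le1$, then $\Delta(n)\le C_p(A/n)^{1/p}$. The constant depends on neither the radius nor the costs.
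\item[(ii)] Suppose that $\cS_1=[0,1]^d$, $c_1(x,x')=\|x-x'\|_2^2$, $\delta_1\le1$ and $p\ge d/2$. Then, for every Borel $g$ with values in $[0,1]$,
\[
\Delta(n)\le C_{p,d}\,\big(n\delta_1^{d/2}\big)^{-1/p}.
\]
For $d\ge5$, this gives $\Delta(n)\le C_d\,\delta_1^{-1}n^{-2/d}$.
\end{enumerate}
\end{theorem}

\section{Motivating Examples Revisited}\label{sec:examples}

\subsection{Dispersion of Treatment Effects}

\begin{proposition}\label{prop:norms}
Let $\cS_1=\cS_2=[0,1]^d$.
\begin{enumerate}
\item[(i)] If $g(x,y)=1-\|x-y\|_2^2/d$, then $\rk_g(\eps)\asymp\eps^{-d/2}$. The same holds for the restriction of $g$ to $[0,1/3]^d\times[2/3,1]^d$.
\item[(ii)] If $g(x,y)=1-\|x-y\|_1^2/d^2$, then $\rk_g(\eps)\asymp\eps^{-(d-1/2)}$.
\end{enumerate}
\end{proposition}

For $d\ge5$, part (i) and Theorem~\ref{thm:rank} recover the upper bound of Chizat et al.\ (2020) and the lower bound of Manole and Niles-Weed (2024). For $d\ge3$, part (ii) gives
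\[
(n\log n)^{-2/(2d-1)}\lesssim R(n)\lesssim n^{-2/(2d-1)}.
\]
This exponent lies strictly between the exponents $1/d$ and $2/d$ for general Lipschitz and smooth costs.

Part (i) also shows that the exponent $2/d$ in Theorem~\ref{thm:robust} cannot be improved. Take both $c_\ell$ quadratic. The triangle inequality and displacement interpolation for the quadratic Wasserstein distance $W_2$ give
\[
\cI_\delta(\mu)=1-\frac1d\Big[\big(W_2(\mu_1,\mu_2)-\sqrt{\delta_1}-\sqrt{\delta_2}\big)^+\Big]^2.
\]
Let $d\ge5$ and $\delta_1,\delta_2\le1/16$. For marginals on the two smaller cubes, $W_2\ge\sqrt5/3>1/2$, so $W_2^2$ is a Lipschitz function of $\cI_\delta$. The minimax risk for $\cI_\delta$ is therefore at least of order $(n\log n)^{-2/d}$.

\subsection{Makarov Bounds}

\begin{proposition}\label{prop:makarov}
Let $g(x,y)=\mathbf 1\{x+y\le z\}$.
\begin{enumerate}
\item[(i)] On $\mathbb R\times\mathbb R$, we have $\rk_g(\eps)\le1/\eps$ for $0<\eps\le1$.
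\item[(ii)] On $[0,1]^d\times[0,1]^d$, with $d\ge2$ and $z=(1,\dots,1)$, we have $\rk_g(1)=\infty$.
\end{enumerate}
\end{proposition}

The scalar bound is thus estimable at rate $n^{-1/2}$. With two or more outcomes, no estimator is uniformly consistent. By Theorem~\ref{thm:robust}(ii), quadratic Wasserstein balls of any positive radius restore an exponent of at least $\min\{1/2,2/d\}$. This is a statistical reason to report robust Makarov bounds, in addition to concern about misspecification.

\subsection{Risk Aggregation and Robust Decisions}

The Expected Shortfall of a bounded aggregate loss $g$ at level $\alpha$ is
\[
\inf_z\Big\{z+(1-\alpha)^{-1}\int(g-z)^+d\gamma\Big\},
\]
which is concave in $\gamma$. Spectral risk measures are mixtures of such functionals and are also concave. The argument in Remark~\ref{rem:concave} therefore applies to their worst-case values, and Theorem~\ref{thm:main} holds for every $L$ and every radius.

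Under data combination, let $\gamma$ be a distribution of $(Y_1,Y_2,X)$, and let $\gamma_\ell$ be the distribution of $(Y_\ell,X)$. For uniformly bounded Borel losses $f_\theta$, bounded costs and a countable action set, the penalized robust value
\[
\inf_\theta\sup_\gamma\Big\{\int f_\theta\,d\gamma-\sum_{\ell=1}^2\lambda_\ell\boldsymbol K_\ell(\mu_\ell,\gamma_\ell)\Big\},\qquad\lambda_1,\lambda_2>0,
\]
satisfies Assumption~\ref{ass:T}. Here the two sources may have different covariate distributions.

Finally, $T(P)=\inf_\theta Pf_\theta$ is concave. Hence sample average approximation estimates the optimal value of every such stochastic program with the minimax exponent.

\section{Concluding Remarks}\label{sec:conclusion}

When the distributions are unrestricted, no bias correction improves the exponent of the plug-in estimator of a bounded concave functional. For marginal problems with two marginals, that exponent can be read from the rank of the objective.

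The results have limits. They do not decide, for a given objective, whether the logarithmic gain is attained, and we do not claim that the power $7/2$ in Corollary~\ref{cor:main} is optimal. They do not cover unbounded objectives under moment conditions. They also do not cover restricted models, such as smooth densities (see Lin et al., 2026) or overlapping marginals constrained to share their covariate distribution. For three or more marginals, the plug-in estimator has the minimax exponent, but we have no rank formula for it.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Alon, N., Ben-David, S., Cesa-Bianchi, N. and Haussler, D. (1997). Scale-sensitive dimensions, uniform convergence, and learnability. \emph{J. ACM} 44.

Berens, H. and Lorentz, G. G. (1972). Inverse theorems for Bernstein polynomials. \emph{Indiana Univ. Math. J.} 21.

Bertsekas, D. P. and Shreve, S. E. (1978). \emph{Stochastic Optimal Control: The Discrete-Time Case}. Academic Press.

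Blais, E., Ferreira Pinto Jr., R. and Harms, N. (2021). VC dimension and distribution-free sample-based testing. \emph{STOC}.

Blanchet, J. and Murthy, K. (2019). Quantifying distributional model risk via optimal transport. \emph{Math. Oper. Res.} 44.

Chizat, L., Roussillon, P., L\'eger, F., Vialard, F.-X. and Peyr\'e, G. (2020). Faster Wasserstein distance estimation with the Sinkhorn divergence. \emph{NeurIPS}.

Develin, M., Santos, F. and Sturmfels, B. (2005). On the rank of a tropical matrix. In \emph{Combinatorial and Computational Geometry}. Cambridge University Press.

Fan, Y., Park, H. and Xu, G. (2023). Quantifying distributional model risk in marginal problems via optimal transport. arXiv preprint.

Hao, Y. and Orlitsky, A. (2020). Data amplification: instance-optimal property estimation. \emph{ICML}.

Helmbold, D., Sloan, R. and Warmuth, M. K. (1990). Learning nested differences of intersection-closed concept classes. \emph{Machine Learning} 5.

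Hundrieser, S., Staudt, T. and Munk, A. (2024). Empirical optimal transport between different measures adapts to lower complexity. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60.

Jiao, J., Han, Y. and Weissman, T. (2018). Minimax estimation of the $L_1$ distance. \emph{IEEE Trans. Inform. Theory} 64.

Jiao, J., Venkat, K., Han, Y. and Weissman, T. (2015). Minimax estimation of functionals of discrete distributions. \emph{IEEE Trans. Inform. Theory} 61.

Kato, K. and Wang, B. (2026). Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713.

Kellerer, H. G. (1984). Duality theorems for marginal problems. \emph{Z. Wahrsch. Verw. Gebiete} 67.

Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113.

Liang, T. (2019). On the minimax optimality of estimating the Wasserstein metric. arXiv preprint.

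Lin, S., Gao, Z., Blanchet, J. and Glynn, P. (2026). Statistical inference in causal partial identification with smooth densities. arXiv:2602.20681.

Mak, W.-K., Morton, D. P. and Wood, R. K. (1999). Monte Carlo bounding techniques for determining solution quality in stochastic programs. \emph{Oper. Res. Lett.} 24.

Manole, T. and Niles-Weed, J. (2024). Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.} 34.

Mendelson, S. and Vershynin, R. (2003). Entropy and the combinatorial dimension. \emph{Invent. Math.} 152.

Minty, G. J. (1962). Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.} 29.

Niles-Weed, J. and Rigollet, P. (2022). Estimation of Wasserstein distances in the spiked transport model. \emph{Bernoulli} 28.

Raskhodnikova, S., Ron, D., Shpilka, A. and Smith, A. (2009). Strong lower bounds for approximating distribution support size and the distinct elements problem. \emph{SIAM J. Comput.} 39.

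Rudelson, M. and Vershynin, R. (2006). Combinatorics of random processes and sections of convex bodies. \emph{Ann. of Math.} 164.

\v Spalek, R. (2008). A dual polynomial for OR. arXiv preprint.

Valiant, G. and Valiant, P. (2011). The power of linear estimators. \emph{FOCS}.

Valiant, P. (2011). Testing symmetric properties of distributions. \emph{SIAM J. Comput.} 40.

Wainwright, M. J. (2019). \emph{High-Dimensional Statistics}. Cambridge University Press.

Wu, Y. and Yang, P. (2016). Minimax rates of entropy estimation on large alphabets via best polynomial approximation. \emph{IEEE Trans. Inform. Theory} 62.
\par}

\appendix

\section{Appendix A: Preliminaries}

The proof of Theorem~\ref{thm:main} uses only elementary probability and convexity. The other proofs use the following published results.

\begin{enumerate}
\item[(A1)] \emph{Duality} (Kellerer, 1984). For bounded Borel $g$ on a product of two Polish spaces, $T_g(\mu)$ is the infimum of $\mu_1\varphi+\mu_2\psi$ over integrable $\varphi,\psi$ that satisfy $\varphi(x)+\psi(y)\ge g(x,y)$ everywhere.

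\item[(A2)] \emph{Symmetrization and Dudley's bound} (Wainwright, 2019, Chapters 4 and 5). Let $\cF$ be a class of $[0,1]$-valued functions on a finite set. Let $\mathcal H(t)$ be the supremum, over probability measures $Q$, of the logarithm of its $L^2(Q)$ covering number at radius $t$. For the empirical measure $\widehat P_n$ of any $P$,
\[
\E\sup_{\varphi\in\cF}|(\widehat P_n-P)\varphi|\le C\inf_{0<\tau\le1}\Big\{\tau+n^{-1/2}\int_\tau^1\sqrt{1+\mathcal H(t)}\,dt\Big\}.
\]

\item[(A3)] \emph{Entropy and shattering} (Mendelson and Vershynin, 2003, Theorem 1). Points $x_1,\dots,x_k$ are $t$-shattered by $\cF$ if there are levels $h_i$ with the following property. For every $I\subset[k]$, some $\varphi\in\cF$ has $\varphi(x_i)\ge h_i+t$ for $i\in I$ and $\varphi(x_i)\le h_i-t$ for $i\notin I$. If $v(t)$ is the largest such $k$, then $\mathcal H(t)\le Cv(ct)\log(2/t)$ for $0<t<1$, where $c>0$ is absolute.

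\item[(A4)] \emph{Estimation of total variation} (Jiao, Han and Weissman, 2018). On an alphabet of size $k\ge\sqrt n$, the total variation distance between two unknown distributions can be estimated from $n$ observations of each with mean absolute error at most $C\sqrt{k/(n\log n)}$.
\end{enumerate}

\section{Appendix B: Technical Lemmas}

\subsection{Reduction to the Bias on a Finite Set}

Let Assumption~\ref{ass:T} hold. Choose $\ell\in[L]$ and a tuple $\mu$ of finitely supported measures. Put $P=\mu_\ell$, let $\cX$ be its support, and define
\[
F(Q)=T(\mu)-T(\mu_1,\dots,\mu_{\ell-1},Q,\mu_{\ell+1},\dots,\mu_L),\qquad Q\in\cP(\cX).
\]
We call $(F,P)$ a \emph{section} of $T$. The function $F$ is convex and $F(P)=0$. Its bias is $b(k)=\E F(\widehat P_k)$, where $\widehat P_k$ is the empirical measure of $k$ draws from $P$. We set $\omega=4R(1)$ and $R(0)=\omega$.

\begin{lemma}\label{lem:reduce}
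\begin{enumerate}
\item[(i)] Every section has $|F|\le\omega$. For all $k\ge0$ and $\eta>0$, there is a symmetric function $\widehat F_k:\cX^k\to[-\omega,\omega]$ such that $\E_Q|\widehat F_k-F(Q)|\le R(k)+\eta$ for all $Q\in\cP(\cX)$.
\item[(ii)] Every section has $0\le b(k+1)\le b(k)\le\Delta(k)$ for $k\ge1$.
\item[(iii)] $\Delta(N)\le L\sup b(N)+10LR(N)$, where the supremum is over all sections.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $k\ge1$. Take an estimator of $T$ with risk at most $R(k)+\eta$. Average it over the other $L-1$ samples and over permutations of the $\ell$th sample, and subtract it from $T(\mu)$. This gives a symmetric $\widehat F_k$ with the stated risk. For $Q,Q'\in\cP(\cX)$ and $\bar Q=(Q+Q')/2$,
\begin{align*}
|F(Q)-F(Q')|&\le\E_Q|\widehat F_1-F(Q)|+\E_{Q'}|\widehat F_1-F(Q')|+2\E_{\bar Q}|\widehat F_1-F(\bar Q)|\\
&\le4(R(1)+\eta).
\end{align*}
Hence $|F|\le\omega$, and we may truncate $\widehat F_k$ to $[-\omega,\omega]$. Take $\widehat F_0=0$.

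(ii) Jensen's inequality gives $b\ge0$. The measure $\widehat P_{k+1}$ is the average of its leave-one-out versions, so $b(k+1)\le b(k)$, as in Mak, Morton and Wood (1999). Applying Jensen's inequality in each of the other arguments gives $b(k)\le T(\mu)-\E T(\widehat\mu_k)\le\Delta(k)$.

(iii) \emph{Step 1: one section.} The point $P$ lies in the relative interior of $\cP(\cX)$. So there is a subgradient $\varphi$ with $P\varphi=0$ and $F(Q)\ge Q\varphi$ for all $Q$. Let $X_1,\dots,X_N$ be the sample, and put
\[
S=\operatorname{sign}(\widehat P_N\varphi),\qquad h(x)=\E[S\mid X_1=x]-\E S.
\]
Then $|h|\le2$, $Ph=0$ and $P(h\varphi)=\E|\widehat P_N\varphi|$. The variables $h(X_i)$ are the projections of $S$ on mutually orthogonal subspaces, so $N\,Ph^2\le1$.

The probability measure $Q=(1+h/2)P$ therefore satisfies $\chi^2(Q^{\otimes N}\|P^{\otimes N})\le e^{1/4}-1<1$. The two product measures are within $1/2$ in total variation. For any estimator, the risks at $P$ and $Q$ thus sum to at least $|F(Q)|/2$, which gives $F(Q)\le4R(N)$. Consequently,
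\[
\E F(\widehat P_N)^-\le\E(\widehat P_N\varphi)^-=\tfrac12P(h\varphi)=Q\varphi\le4R(N),
\]
and $\E|F(\widehat P_N)|\le b(N)+8R(N)$.

\emph{Step 2: finite supports.} Let $\Delta_{\rm fin}(N)$ be the worst plug-in risk over finitely supported tuples. Replace the marginals by their empirical measures one at a time. Given the earlier samples, each increment is $-F(\widehat P_N)$ for some section. Hence $\Delta_{\rm fin}(N)\le L\sup b(N)+8LR(N)$.

\emph{Step 3: arbitrary supports.} Fix $\mu\in\mathcal M$ and a bounded estimator $\widehat T$ based on $N$ observations, with worst-case risk at most $R(N)+\eta$. Draw $M$ points from each $\mu_\ell$, and then resample $N$ points with replacement from each of these samples. Conditioning on the first stage shows that, on the resampled data,
\[
\E|T(\widehat\mu_N)-\widehat T|\le\Delta_{\rm fin}(N)+R(N)+\eta.
\]
The law of the resampled data is within $LN^2/M$ in total variation of the law of a sample from $\mu$. Letting $M\to\infty$ gives the same inequality under $\E_\mu$. The triangle inequality now yields $\Delta(N)\le\Delta_{\rm fin}(N)+2R(N)$.
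\end{proof}

\subsection{Weights with Matching Moments}

The use of squares as interpolation nodes follows \v Spalek (2008). The additional nodes provide the bound on $\vartheta$ below.

\begin{lemma}\label{lem:weights}
Let $0<a<1/2$, $s=1-2a$, $H=576/s^4$ and $\kappa\ge2$. For every integer $D\ge1$, there are finitely supported probability measures $\rho_0$ on $\{0\}\cup[1,\kappa HD^2]$ and $\rho_1$ on $[1,\kappa HD^2]$ whose moments agree up to order $D$. Their common mean is at most $4$, and
\[
\vartheta:=\sum_{u>0}\rho_0(u)^{1-a}u^a\le\kappa^{-s}(1+s/4).
\]
\end{lemma}

\begin{proof}
Let $U=\{1,\kappa\}\cup\{\kappa Hj^2:j\in[D]\}$, and put $w_u=\prod_{v\in U\setminus\{u\}}v/(v-u)$ for $u\in U$. By Lagrange interpolation, $q(0)=\sum_uw_uq(u)$ for every polynomial $q$ of degree at most $D$.

Consider the signed measure with mass $1$ at $0$ and mass $-w_u$ at each $u\in U$. Its positive and negative parts have a common total mass $Z$. Divide them by $Z$ to obtain $\rho_0$ and $\rho_1$. Their moments agree up to order $D$, and $\rho_1(0)=0$. Since $w_1\ge\kappa/(\kappa-1)$, we have $\rho_0(1)=0$ and $Z\ge\kappa/(\kappa-1)$. Next,
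\[
|w_\kappa|=\frac1{\kappa-1}\prod_{j=1}^D\Big(1-\frac1{Hj^2}\Big)^{-1}\le\frac{(1-2/H)^{-1}}{\kappa-1},
\]
so $\rho_0(\kappa)\le(1+4/H)/\kappa$. For the remaining nodes, use
\[
\prod_{i\in[D]\setminus\{j\}}\frac{i^2}{|i^2-j^2|}=\frac{2\,(D!)^2}{(D-j)!\,(D+j)!}\le2.
\]
It follows that
\[
\rho_0(\kappa Hj^2)\le\frac2{(\kappa Hj^2-1)(Hj^2-1)}\le\frac4{\kappa H^2j^4}.
\]
The mean is therefore at most $1+4/H+(4/H)\sum_jj^{-2}\le4$. Finally, $H^{3a-2}\le H^{-1/2}=s^2/24$ and $\sum_jj^{-1-3s}\le4/(3s)$, so
\[
\vartheta\le\kappa^{-s}\Big(1+\frac4H+4H^{3a-2}\sum_{j\ge1}j^{-1-3s}\Big)
\le\kappa^{-s}\Big(1+\frac s{144}+\frac{2s}9\Big)\le\kappa^{-s}\Big(1+\frac s4\Big).\qedhere
\]
\end{proof}

\subsection{A Recursion for the Bias}

Fix a section $(F,P)$. Let $J_r$ be a Poisson variable with mean $r$, and define
\[
B(r)=\E\,b(J_r+1),\qquad\bar R(r)=\E R(J_r).
\]
Both functions take values in $[0,\omega]$, and $\bar R$ is nonincreasing. Markov's inequality and Jensen's inequality, together with $\E(J_r+1)^{-1}\le1/r$, give
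\begin{equation}\label{eq:poisson}
b(N)\le2B(N/2),\qquad\E(J_r+1)^{-a}\le r^{-a}.
\end{equation}

\begin{lemma}\label{lem:recursion}
In the setting of Lemma~\ref{lem:weights}, suppose that $r\ge1$ and $D\ge2\log r$. Then
\[
B(r)\le\sum_{u>0}\rho_0(u)\,B\Big(\frac{r\rho_0(u)}u\Big)+2\bar R\Big(\frac r{40\kappa HD}\Big)+\frac{14\omega}{\sqrt r}.
\]
\end{lemma}

\begin{proof}
Write $|M|$ for the mass of a finite nonnegative measure $M$ on $\cX$. Extend $F$ by $\bar F(M)=|M|F(M/|M|)$, where $F(M/|M|)$ is read as $0$ when $M=0$. The extension is convex and positively homogeneous, hence subadditive.

For $i\in\{0,1\}$, define the random measure
\[
M_i=\rho_i(0)P+\sum_{u>0}\frac ur\,\Xi_{i,u},
\]
where the $\Xi_{i,u}$ are independent Poisson point processes on $\cX$ with intensities $(r\rho_i(u)/u)P$. Then $\E|M_i|=1$ and $\operatorname{Var}|M_i|=r^{-1}\sum_uu\rho_i(u)\le4/r$. Hence
\begin{equation}\label{eq:mass}
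\E\big||M_i|-1\big|\le2r^{-1/2},\qquad\mathbb P(|M_i|<1/2)\le4r^{-1/2}.
\end{equation}

\emph{Step 1: the mean of $\bar F$ under each prior.} If $\Xi$ is a Poisson process with intensity $\tau P$, then $\E\bar F(\Xi)=\E[J_\tau b(J_\tau)]=\tau B(\tau)$. Subadditivity and $F(P)=0$ give
\begin{equation}\label{eq:prior0}
\E\bar F(M_0)\le\sum_{u>0}\rho_0(u)\,B\big(r\rho_0(u)/u\big).
\end{equation}

To bound $\E\bar F(M_1)$ from below, start with a Poisson process $\Xi$ of intensity $rP$. Independently give each point the mark $u$ with probability $\rho_1(u)/u$, and discard it with the remaining probability. This is possible because $\rho_1$ is supported on $[1,\infty)$. The marked points form the processes $\Xi_{1,u}$. Each point of $\Xi$ has expected weight $\sum_u(\rho_1(u)/u)(u/r)=1/r$. Since $\rho_1(0)=0$, we get $\E[M_1\mid\Xi]=\Xi/r$. Jensen's inequality gives
\begin{equation}\label{eq:prior1}
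\E\bar F(M_1)\ge\E\bar F(\Xi/r)=B(r).
\end{equation}

\emph{Step 2: the priors generate almost the same data.} Put $t=r/(20\kappa HD)$. Given $M_i$, let $Z_i$ be a Poisson process with intensity $tM_i$. Each point of $\Xi_{i,u}$ produces a Poisson number of coincident observations, with mean $z_u=tu/r\le D/20$. The component $\rho_i(0)P$ produces single observations with intensity $t\rho_i(0)P$.

Group the points by the number $k$ of observations they produce. Unconditionally, $Z_i$ has the law of $\sum_{k\ge1}kZ_{i,k}$, where the $Z_{i,k}$ are independent Poisson processes with intensities $\Lambda_{i,k}P$ and
\[
\Lambda_{i,k}=t\sum_{u\ge0}\rho_i(u)\frac{e^{-z_u}z_u^{k-1}}{k!}\qquad(0^0=1).
\]
The total variation distance between the laws of $Z_0$ and $Z_1$ is thus at most $\sum_k|\Lambda_{0,k}-\Lambda_{1,k}|$.

Expand $e^{-z}z^{k-1}/k!$ in powers of $z$. The terms of degree at most $D$ cancel by Lemma~\ref{lem:weights}. The absolute values of the coefficients of $z^j$, summed over $k$, total at most $2^j/j!$. Using $j!\ge(j/e)^j$, we bound the distance by
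\[
t\sum_{j>D}\frac{(D/10)^j}{j!}\le t\sum_{j>D}e^{-j}\le te^{-D}\le r^{-1/2}.
\]

\emph{Step 3: apply an estimator.} Given $M_i$, the process $Z_i$ consists of a Poisson number of independent draws from $M_i/|M_i|$, and this number has mean $t|M_i|$. Let $\widehat F(Z_i)$ be the estimator of Lemma~\ref{lem:reduce}(i) for the observed number of draws. Then
\[
\E\big[|\widehat F(Z_i)-F(M_i/|M_i|)|\ \big|\ M_i\big]\le\bar R(t|M_i|)+\eta.
\]
Also $|\bar F(M_i)-F(M_i/|M_i|)|\le\omega\big||M_i|-1\big|$. By \eqref{eq:mass},
\[
|\E\widehat F(Z_i)-\E\bar F(M_i)|\le\bar R(t/2)+6\omega r^{-1/2}+\eta.
\]
Step 2 gives $|\E\widehat F(Z_1)-\E\widehat F(Z_0)|\le2\omega r^{-1/2}$. Combine these bounds with \eqref{eq:prior0} and \eqref{eq:prior1}, and let $\eta\downarrow0$.
\end{proof}

\subsection{The Rank and the Plug-in Risk}

In this subsection $L=2$, $T=T_g$, and $g$ is Borel with values in $[0,1]$.

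\begin{lemma}\label{lem:lower}
If $\rk_g(\eps)\ge2n$, then $\Delta(n)\ge\eps/2$.
\end{lemma}

\begin{proof}
Take $k=2n$ pairs that are $\eps$-separated. By \eqref{eq:pair}, the $x_i$ are distinct and so are the $y_i$. Let $\mu_1,\mu_2$ be uniform on these points, so that $T(\mu)=k^{-1}\sum_i(\alpha_i+\beta_i)$. If $\widehat p,\widehat q$ are the empirical weights, then
\[
T(\widehat\mu_n)\le\sum_i(\widehat p_i\alpha_i+\widehat q_i\beta_i)-\eps\Big(1-\sum_i\min\{\widehat p_i,\widehat q_i\}\Big).
\]
The last sum is at most the $\widehat p$-mass of the support of $\widehat q$, whose expectation is at most $n/k=1/2$. Taking expectations proves the claim.
\end{proof}

The next proof adapts the leave-one-out analysis of the closure algorithm (Helmbold, Sloan and Warmuth, 1990). Entropy bounds without logarithmic loss for general function classes are due to Rudelson and Vershynin (2006). The structure of dual potentials allows a short direct argument.

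\begin{lemma}\label{lem:upper}
\begin{enumerate}
\item[(i)] If $\rk_g(\eps)<\infty$ for all $\eps>0$, then $\Delta(n)\to0$.
\item[(ii)] If $\rk_g(\eps)\le A\eps^{-p}$ on $(0,1]$ with $p>2$, then $\Delta(n)\le C_p(A/n)^{1/p}$.
\item[(iii)] If $\dim g<2$, then $\Delta(n)\lesssim n^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: finite supports suffice.} Fix $\mu$ and $\eta>0$. Choose a coupling $\gamma$ and, by (A1), a dual pair $(\varphi,\psi)$, both with values within $\eta$ of $T(\mu)$. Draw $M$ independent pairs from $\gamma$, and let $\nu$ consist of their two empirical marginals. Then $T(\nu)$ lies between the sample averages of $g(x,y)$ and of $\varphi(x)+\psi(y)$. So $\limsup_M\E|T(\nu)-T(\mu)|\le\eta$.

Sample $n$ points from each of $\nu_1,\nu_2$ by choosing $2n$ independent uniform indices in $[M]$. The indices are distinct with probability tending to one, and in that case the data are a sample from $\mu$. Hence $\Delta(n)\le\Delta_{\rm fin}(n)+\eta$.

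We may therefore work on finite sets $\cX\subset\cS_1$ and $\mathcal Y\subset\cS_2$, provided that our bounds do not depend on them. Let $\cF$ be the class of $[0,1]$-valued functions on $\cX$ of the form
\begin{equation}\label{eq:potential}
\varphi(x)=\max_{y\in\mathcal Y}\{g(x,y)-\psi(y)\}.
\end{equation}
Every function of this form has oscillation at most one, so it lies in $\cF$ after a constant is added. By linear programming duality,
\[
|T(P',Q)-T(P,Q)|\le\sup_{\varphi\in\cF}|(P'-P)\varphi|.
\]
The second marginal is treated symmetrically. By (A2), it remains to bound the entropy $\mathcal H$ of $\cF$.

\emph{Step 2: reconstruction from sampled values.} For $\varphi\in\cF$ and $\xi=(\xi_1,\dots,\xi_m)\in\cX^m$, put
\[
\varphi_\xi(x)=\max_{y\in\mathcal Y}\Big\{g(x,y)-\max_{j\in[m]}\big[g(\xi_j,y)-\varphi(\xi_j)\big]\Big\}.
\]
The inner maximum is at most $\psi(y)$, so $\varphi_\xi\ge\varphi$. Also $\varphi_\xi\le2$. The function $\varphi_\xi$ depends on $\varphi$ only through the values $\varphi(\xi_j)$, and this dependence is $1$-Lipschitz in the supremum norm.

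Given $m+1$ points, let $\xi_{-i}$ omit the $i$th. Let $I$ be the set of indices $i$ with $\varphi_{\xi_{-i}}(\xi_i)\ge\varphi(\xi_i)+\eps$. For each $i\in I$, there is $y_i$ such that
\[
g(\xi_i,y_i)-\varphi(\xi_i)\ge g(\xi_j,y_i)-\varphi(\xi_j)+\eps\qquad\text{for all }j\ne i.
\]
The pairs $(\xi_i,y_i)$, $i\in I$, are $\eps$-separated, with $\alpha_i=\varphi(\xi_i)$ and $\beta_i=g(\xi_i,y_i)-\alpha_i$. So $|I|\le\rk_g(\eps)$.

Now draw the points independently from any $Q\in\cP(\cX)$. By exchangeability, $\E\,Q(\varphi_\xi-\varphi\ge\eps)\le\rk_g(\eps)/m$. For $0<t\le1$, choose
\[
m=m(t):=\Big\lceil t^{-2}\int_t^22\eps\rk_g(\eps)\,d\eps\Big\rceil.
\]
Integrating the tail bound gives $\E\|\varphi_\xi-\varphi\|_{L^2(Q)}^2\le2t^2$.

\emph{Step 3: entropy.} Let $\mathcal A\subset\cF$ be a finite subset of an $L^2(Q)$ ball with center $\varphi_0$ and radius $16t$, with pairwise distances greater than $8t$. Call $\varphi\in\mathcal A$ \emph{good} if
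\[
\|\varphi_\xi-\varphi\|_{L^2(Q)}^2\le8t^2\qquad\text{and}\qquad\sum_{j=1}^m|\varphi(\xi_j)-\varphi_0(\xi_j)|\le64tm.
\]
By Markov's inequality, each $\varphi$ is good with probability at least $1/2$. Fix $\xi$ for which at least half of $\mathcal A$ is good.

Encode a good $\varphi$ by the integers $\lfloor(\varphi-\varphi_0)(\xi_j)/t\rfloor$, $j\in[m]$. The code has $\ell_1$ norm at most $65m$, so there are at most $2^m\binom{66m}{m}\le2^{67m}$ codes. Two good functions with the same code are within $(2\sqrt8+1)t<8t$ of each other, and hence coincide. Thus $|\mathcal A|\le e^{Cm(t)}$.

The part of $\cF$ in any ball of radius $16t$ can therefore be covered by $e^{Cm(t)}$ balls of radius $8t$. Iterating from radius one gives
\begin{equation}\label{eq:entropy}
\mathcal H(2^{-i})\le C\sum_{j=1}^im(2^{-j-3}).
\end{equation}

\emph{Step 4: conclusion.} Under (i), the right side of \eqref{eq:entropy} is finite and does not depend on $\cX$ or $\mathcal Y$. So (A2) gives $\Delta(n)\to0$.

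Under (ii), $A\ge1$ and $m(t)\le C_pAt^{-p}$, so $\mathcal H(t)\le C_pAt^{-p}$. Apply (A2) with $\tau=\min\{1,(A/n)^{1/p}\}$.

For (iii), suppose that $x_1,\dots,x_k$ are $t$-shattered with levels $h_i$. For each $i$, take the function that is high only at $x_i$, and let $y_i$ attain its maximum in \eqref{eq:potential} at $x_i$. Then $g(x_i,y_i)-h_i\ge g(x_j,y_i)-h_j+2t$ for $j\ne i$. Hence $v(t)\le\rk_g(2t)$. By (A3), $\mathcal H(t)\lesssim t^{-p}$ for some $p<2$, so the integral in (A2) converges at zero.
\end{proof}

\section{Appendix C: Proofs of Main Results}

\subsection{Proofs in Section~\ref{sec:main}}

\subsubsection{Proof of Theorem~\ref{thm:main}}

(i) Put $A=\max_{1\le m\le n}m^aR(m)$. Then $\omega\le4A$, and $R(k)\le4A\{(k+1)^{-a}+n^{-a}\}$ for every $k\ge0$. By \eqref{eq:poisson},
\[
\bar R(\tau)\le4A(\tau^{-a}+n^{-a})\qquad\text{for all }\tau>0.
\]
Let $N_0=\lceil n\log n\rceil$, $D=\lceil2\log N_0\rceil$ and $\kappa=2$. With $s=1-2a$, Lemma~\ref{lem:weights} gives
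\[
\vartheta\le2^{-s}(1+s/4)\le(1-s/2)(1+s/4)\le1-s/4.
\]

Fix a section, and set $B^*=\sup_{0<r\le N_0/2}r^aB(r)$. This is finite because $B\le\omega$. Let $1\le r\le N_0/2$. Each argument $r\rho_0(u)/u$ in Lemma~\ref{lem:recursion} is at most $r$, so
\[
r^aB(r)\le\vartheta B^*+8A\big\{(80HD)^a+(r/n)^a\big\}+56A\le\vartheta B^*+CAs^{-2}(\log n)^a.
\]
Here we used $H^a\le24/s^2$, $D\le C\log n$ and $r/n\le C\log n$. For $r<1$, the same bound holds because $r^aB(r)\le4A$. Taking the supremum and rearranging gives $B^*\le CAs^{-3}(\log n)^a$.

For $N\ge N_0$, Lemma~\ref{lem:reduce}(ii) and \eqref{eq:poisson} now give
\[
b(N)\le2B(N_0/2)\le CAs^{-3}n^{-a}.
\]
Since $N_0\ge n$, we also have $R(N)\le An^{-a}$. Lemma~\ref{lem:reduce}(iii) yields \eqref{eq:main}.

(ii) The upper bound follows from $R\le\Delta$. Choose positive constants $c_0,C_0$ such that $\Delta(N)\ge c_0N^{-a}$ for $N\ge2$ and $\Delta(N)\le C_0N^{-a}$ for $N\ge1$. By Lemma~\ref{lem:reduce}(ii) and \eqref{eq:poisson}, every section has $B(r)\le C_0r^{-a}$ for all $r>0$.

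Fix $\kappa$ so large that $4LC_0\vartheta\le c_0/2$ for every $D$. Take
\[
N=\lceil480\kappa Hn\log n\rceil,\qquad r=N/2,\qquad D=\lceil2\log N\rceil.
\]
For large $n$ we have $D\le3\log n$, so $r/(40\kappa HD)\ge2n$. Chebyshev's inequality gives $\bar R(2n)\le R(n)+2\omega/n$. By Lemma~\ref{lem:recursion} and \eqref{eq:poisson}, uniformly over sections,
\[
b(N)\le4C_0\vartheta N^{-a}+4R(n)+O(n^{-1}+N^{-1/2}).
\]
The last term is $o(N^{-a})$ because $a<1/2$. Lemma~\ref{lem:reduce}(iii) gives
\[
c_0N^{-a}\le\tfrac12c_0N^{-a}+14LR(n)+o(N^{-a}).
\]
Thus $R(n)\gtrsim(n\log n)^{-a}$ for large $n$. Monotonicity of $R$ extends the bound to all $n\ge2$. \qed

\subsubsection{Proof of Corollary~\ref{cor:main}}

For large $N$, apply \eqref{eq:main} with $n=\lfloor N/\log N\rfloor$. If $R(n)\to0$, the maximum in \eqref{eq:main} tends to zero for any fixed $a$. Together with $R\le\Delta$, this proves (i).

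If $R(m)\le Am^{-a}$ for all $m$, the maximum is at most $An^{-a}$. This proves the first claim of (ii). If $R(m)\le Am^{-1/2}$, use the same bound with $a=1/2-1/\log n$. It gives $\Delta(N)\le CLA(\log n)^3n^{-1/2}$, which is the second claim. Part (iii) follows from (ii) and $R\le\Delta$. \qed

\subsubsection{Proof of Proposition~\ref{prop:sharp}}

(i) Partition $\mathbb N$ into blocks $E_j$ of size $2^j$, $j\ge0$. Let $g(x,y)=2^{-aj}$ if $x=y\in E_j$, and let $g=0$ off the diagonal. A maximal coupling is optimal, so
\[
T_g=\sum_j2^{-aj}V_j,\qquad V_j=\sum_{x\in E_j}\min\{\mu_1(x),\mu_2(x)\},\qquad\sum_jV_j\le1.
\]
The diagonal pairs in $E_j$ show that $\rk_g(2^{-aj})\ge2^j$. Lemma~\ref{lem:lower} gives $\Delta(n)\gtrsim n^{-a}$.

We estimate $V_j$ in three ranges. If $2^j<\sqrt n$, use the plug-in estimator, whose risk is at most $2\sqrt{2^j/n}$. These blocks contribute $O(n^{-1/4-a/2})$.

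If $\sqrt n\le2^j\le n\log n$, merge $E_j^c$ into one symbol. Then $1-V_j$ is the total variation distance between the merged distributions plus $\min_\ell\mu_\ell(E_j^c)$. By (A4), it can be estimated with risk $O(\sqrt{2^j/(n\log n)}+n^{-1/2})$. Since $a<1/2$, these blocks contribute $O((n\log n)^{-a})$.

Estimate the remaining $V_j$ by zero, at a total cost of at most $(n\log n)^{-a}$. The three contributions sum to $O((n\log n)^{-a})$.

(ii) Let $q=\sum_xP(x)^2$. Its plug-in value is at least $1/n$, while $q$ can be arbitrarily small. Hence $\Delta(n)\ge n^{-1/4}$.

Let $\widehat q$ be the fraction of pairs of observations that coincide. It is unbiased. Since $\sum_xP(x)^3\le q^{3/2}$, its variance is at most $C(q/n^2+q^{3/2}/n)$. If $q\ge n^{-2}$, then
\[
\E|\widehat q^{\,1/4}-q^{1/4}|\le q^{-3/4}\E|\widehat q-q|\le Cn^{-1/2}.
\]
If $q<n^{-2}$, Jensen's inequality bounds the left side by $2q^{1/4}\le2n^{-1/2}$. \qed

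\subsection{Proofs in Section~\ref{sec:rank}}

\subsubsection{Proof of Theorem~\ref{thm:rank}}

Lemmas~\ref{lem:lower} and~\ref{lem:upper}(i) show that $\Delta(n)\to0$ exactly when the rank is finite at every scale. Corollary~\ref{cor:main}(i) then proves (i).

Lemma~\ref{lem:upper}(ii) gives $e(\Delta)\ge1/p$ for every $p>\max\{2,\dim g\}$. Conversely, suppose that $\Delta(n)\le An^{-a}$ with $a>0$. By Lemma~\ref{lem:lower}, $\rk_g(\eps)<2n$ whenever $An^{-a}<\eps/2$. So $\rk_g(\eps)\lesssim\eps^{-1/a}$ and $\dim g\le1/a$. Together with Corollary~\ref{cor:main}(iii), this proves (ii).

Part (iii) follows from Lemmas~\ref{lem:lower} and~\ref{lem:upper} and Theorem~\ref{thm:main}(ii). \qed

\subsubsection{Proof of Theorem~\ref{thm:robust}}

Each $g_\lambda$ takes values in $[0,1]$. It is a supremum of continuous functions, so it is Borel. In \eqref{eq:dual} we may restrict to $\lambda_\ell\delta_\ell\le1$, because $\lambda=0$ gives a value of at most one.

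Let $G$ be the set of $\lambda$ with $\lambda_\ell\delta_\ell\in\{0,1/n,\dots,1\}$ for both $\ell$. Since $g_\lambda$ is nonincreasing in $\lambda$, rounding $\lambda$ up to $G$ raises the objective in \eqref{eq:dual} by at most $2/n$. Hence
\[
|\cI_\delta(\widehat\mu_n)-\cI_\delta(\mu)|\le\frac2n+\max_{\lambda\in G}|T_{g_\lambda}(\widehat\mu_n)-T_{g_\lambda}(\mu)|.
\]
Changing one observation changes each term in the maximum by at most $1/n$. The bounded differences inequality and $|G|=(n+1)^2$ give
\begin{equation}\label{eq:grid}
\E|\cI_\delta(\widehat\mu_n)-\cI_\delta(\mu)|\le\max_{\lambda\in G}\E|T_{g_\lambda}(\widehat\mu_n)-T_{g_\lambda}(\mu)|+C\sqrt{\frac{\log(2n)}n}.
\end{equation}
The last term is at most $C_pn^{-1/p}$. It remains to bound the rank of $g_\lambda$ for $\lambda\in G$.

Let the pairs $(x_i,y_i)$ be $\eps$-separated for $g_\lambda$, with numbers $\alpha_i,\beta_i$. Choose $(x_i',y_i')$ that attains the supremum defining $g_\lambda(x_i,y_i)$ to within $\eps/2$.

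(i) Put $\alpha_i'=\alpha_i+\lambda_1c_1(x_i,x_i')$ and $\beta_i'=g(x_i',y_i')-\alpha_i'$. Then $\beta_i'\ge\beta_i+\lambda_2c_2(y_i,y_i')-\eps/2$. For $i\ne j$,
\[
g(x_i',y_j')\le g_\lambda(x_i,y_j)+\lambda_1c_1(x_i,x_i')+\lambda_2c_2(y_j,y_j')\le\alpha_i'+\beta_j'-\eps/2.
\]
Thus $\rk_{g_\lambda}(\eps)\le\rk_g(\eps/2)$. Apply Lemma~\ref{lem:upper}(ii) in \eqref{eq:grid}.

(ii) Using $(x_i',y_i')$ in the definition of $g_\lambda(x_j,y_i)$ gives
\[
g_\lambda(x_j,y_i)\ge g_\lambda(x_i,y_i)-\eps/2-\lambda_1\big(\|x_j-x_i'\|_2^2-\|x_i-x_i'\|_2^2\big).
\]
Add the inequality with $i$ and $j$ exchanged, and use \eqref{eq:pair}. This yields $2\lambda_1\langle x_i-x_j,x_i'-x_j'\rangle\ge\eps$. As in Minty (1962), pass to the sums $x_i+x_i'$. Since $\lambda_1\le1/\delta_1$,
\[
\|(x_i+x_i')-(x_j+x_j')\|_2^2\ge4\langle x_i-x_j,x_i'-x_j'\rangle\ge2\eps\delta_1.
\]
These sums lie in $[0,2]^d$. Hence, for $\eps\le1$,
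\[
\rk_{g_\lambda}(\eps)\le C_d(\eps\delta_1)^{-d/2}\le C_d\,\delta_1^{-d/2}\eps^{-p}.
\]
Apply Lemma~\ref{lem:upper}(ii) in \eqref{eq:grid} again. \qed

\subsection{Proofs in Section~\ref{sec:examples}}

\subsubsection{Proof of Proposition~\ref{prop:norms}}

Adding a constant to $g$ leaves its rank unchanged, and multiplying $g$ by a positive constant rescales $\eps$. We may therefore take $g=-c$, where $c$ is the squared distance.

(i) Inequality \eqref{eq:pair} gives $\langle x_i-x_j,y_i-y_j\rangle\ge\eps$. The points $x_i+y_i$ are thus at least $2\sqrt\eps$ apart, and $\rk_g(\eps)\lesssim\eps^{-d/2}$.

Conversely, let the $x_i$ form a grid of spacing $\sqrt\eps$ in $[0,1/3]^d$, and put $y_i=x_i+(2/3,\dots,2/3)$. Then $c(x_i,y_j)$ differs from $\|x_i-x_j\|_2^2$ by a function of $i$ plus a function of $j$. So these pairs are $\eps$-separated.

(ii) For the lower bound, take the pairs $x=(w,v)$, $y=(w,v+1/2)$. Here $w$ ranges over a grid of spacing $2\eps$ in $[0,1]^{d-1}$, and $v$ over a grid of spacing $\sqrt\eps$ in $[0,1/4]$. We have
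\[
c\big((w,v),(w',v'+\tfrac12)\big)\ge\tfrac14+v'-v+(v'-v)^2+\tfrac12\|w-w'\|_1,
\]
with equality when $(w,v)=(w',v')$. Otherwise the last two terms sum to at least $\eps$. The pairs are therefore $\eps$-separated, and their number is of order $\eps^{-(d-1/2)}$.

For the upper bound, take any $\eps$-separated family and put $r_i=\|x_i-y_i\|_1$. Split it into $2d$ classes according to a coordinate of $y_i-x_i$ of largest absolute value, and its sign. By symmetry it suffices to treat the class in which $e_i:=y_{i,d}-x_{i,d}\ge r_i/d$. Split this class into $O(\eps^{-(d-1)})$ groups, within which the vectors of the first $d-1$ coordinates of the $x_i$ differ by at most $\eps/(4d)$ in $\ell_1$ norm.

Let $i\ne j$ belong to one group, and put $h=x_{j,d}-x_{i,d}$. Replace the last coordinate of $x_i$ by that of $x_j$. If $h\le e_i$, the distance to $y_i$ becomes $r_i-h$. If $h>e_i$, it becomes at most $r_i+h$, and $r_i\le dh$. Replacing the other coordinates changes $c$ by at most $\eps/2$, since $c$ is $2d$-Lipschitz in $x$. In both cases,
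\[
c(x_j,y_i)-c(x_i,y_i)\le\eps/2-2r_ih+(4d+1)h^2.
\]
Add the inequality with $i$ and $j$ exchanged, and use \eqref{eq:pair}. This gives
\[
h\,\{r_j-r_i+(4d+1)h\}\ge\eps/2,\qquad\text{so}\qquad|r_j-r_i+(4d+2)h|\ge\sqrt{2\eps}.
\]
Within a group, the bounded numbers $r_i+(4d+2)x_{i,d}$ are thus at least $\sqrt{2\eps}$ apart. Each group has $O(\eps^{-1/2})$ members, which proves the upper bound. \qed

\subsubsection{Proof of Proposition~\ref{prop:makarov}}

(i) Take $k\ge2$ pairs that are $\eps$-separated, ordered so that $x_1<\dots<x_k$. For $i<j$, monotonicity gives $g(x_i,y_j)\ge g(x_j,y_j)$, so $\alpha_i-\alpha_j\ge\eps$. Hence
\[
0\le g(x_k,y_1)\le g(x_1,y_1)-(\alpha_1-\alpha_k)-\eps\le1-k\eps.
\]

(ii) Take distinct $t_i\in[0,1]$, and put $x_i=(t_i,1-t_i,0,\dots,0)$ and $y_i=z-x_i$. Then $g(x_i,y_j)=\mathbf 1\{x_i\le x_j\}=\mathbf 1\{i=j\}$. Any finite number of these pairs is $1$-separated. \qed

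\end{document}
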